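\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\title[Conformal invariance of critical eigenvectors]{Conformal invariance and multifractality of eigenvectors of a critical power-law random band matrix}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
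We study the critical Moshe-Neuberger-Shapiro ensemble, a Gaussian Hermitian power-law band matrix whose sites are randomly placed on a circle. For every bandwidth and energy, we prove that the intensities of the eigenvectors converge to a singular continuous random measure whose law is covariant under all M\"obius transformations of the circle. From this symmetry we deduce that the multifractal exponents of the limit exist for $0<q<1$ and satisfy $\Delta_q=\Delta_{1-q}$. We also prove that the upper and lower generalized dimensions lie strictly between $0$ and $1$ for all $q>0$, and that they depend on $q$. No expansion in the bandwidth is used.
\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to construct the scaling limit of the eigenvectors of a critical random matrix, and to show that it is conformally invariant and multifractal. A random band matrix whose variances decay as $b^2/|j-k|^2$ is expected to sit at an Anderson transition for every bandwidth $b$ \cite{prbm,EMrev}. For small $b$, Levitov \cite{lev} and Mirlin and Evers \cite{em} described its eigenvectors by an approximate renormalization group. Fyodorov, Kupiainen and Webb \cite{fkw} analyzed the resulting Levitov-Mirlin-Evers (LME) recursion rigorously. They left open the passage to an actual random matrix, and the description of the geometry of its eigenvectors.

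We take up these questions for the ensemble of Moshe, Neuberger and Shapiro (MNS) \cite{mns}. It is a critical power-law band matrix on a circle, with sites that form a repulsive gas instead of a lattice. Its eigenvalues are free fermions at positive temperature and are well understood \cite{mns,joh,lw}. Kravtsov and Muttalib \cite{km} argued that it is in the universality class of the lattice model, with multifractal eigenvectors.

Multifractality expresses invariance under dilations. Whether critical eigenfunctions have the larger conformal symmetry is a well-known question, and in dimension two and higher there are arguments that they do not \cite{pg}. We show that in the present one-dimensional model they do, for every $b$. The symmetry then does the work of the renormalization group. It turns the moments of an eigenvector into positive definite functions on the hyperbolic plane, which forces the multifractal exponents to exist. It also maps any small scale to the scale of the whole circle. There the spectrum is discrete, and we can prove that the exponents are non-trivial.

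Earlier rigorous work concerns other regimes or other models. Fan, Yang and Yin \cite{fyy} bound the localization length of power-law band matrices from below when the bandwidth grows as a power of the size. Von Soosten and Warzel \cite{sw} treat the hierarchical analogue away from its critical point. Limits of eigenvalues marked by eigenvector profiles have been constructed for short-range one-dimensional models whose size is comparable to the localization length \cite{dl,gr}. Fractal scaling has been studied in the Rosenzweig-Porter model, which has no spatial structure \cite{fss}, and for toral Schr\"odinger operators \cite{ku}. We know of no earlier proof of a conformally invariant scaling limit for eigenvectors at an Anderson transition.

Section 2 defines the model and states the results, and Section 3 collects the known facts that we use. In Section 4 we construct the limit from a gas of Brownian loops, and in Section 5 we prove its conformal covariance. Section 6 proves that the exponents exist and Section 7 that they are non-trivial. Section 8 returns to the inverse participation ratios of the finite matrix. Section 9 discusses what we do not prove, in particular the case of equally spaced sites and the existence of the exponents for $q>1$.

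\section{The model and the main results}

Let $\T$ be the unit circle, $m$ its normalized arc length and $\D$ the unit disc. Fix $b>0$ and put $\lambda=e^{2\pi b}-1$. For $n\geq1$ let
\[
s_n(v,v')=\frac{1}{n^{-2}+|v-v'|^2},\qquad v,v'\in\T .
\]

\begin{definition}
The sites $v_1,\dots,v_N\in\T$ and their number $N\geq0$ have law proportional to
\begin{equation}\label{sites}
\frac{(\lambda n)^N}{N!}\prod_{j<k}|v_j-v_k|^2s_n(v_j,v_k)\prod_j m(dv_j).
\end{equation}
Given the sites, $H$ is an $N\times N$ Hermitian matrix whose entries on and above the diagonal are independent centered Gaussians (circular complex off the diagonal) with $\E|H_{jk}|^2=s_n(v_j,v_k)$.
\end{definition}

Let $V=\diag(v_j)$. Define $p\in(0,1)$ by $(1-p)^2/p=n^{-2}$. By Cauchy's formula the density in \eqref{sites} is $\det[\lambda\sqrt p/(1-pv_j\bar v_k)]/N!$. So the sites are a determinantal process with kernel $\sum_{k\geq0}\nu_k(v\bar v')^k$, where $\nu_k=\lambda p^{k+1/2}/(1+\lambda p^{k+1/2})$. In particular $N$ has variance $O(n)$ and
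\begin{equation}\label{global}
\frac{\E N}{n}\to\log(1+\lambda)=2\pi b,\qquad
\frac{\E|\tr V|^2}{n}=\frac1n\sum_k\nu_k(1-\nu_{k+1})\to\frac{\lambda}{1+\lambda}.
\end{equation}
The mean distance between neighboring sites is thus $1/(bn)$. If they were equally spaced, $H/n$ would have the periodic version of the variance profile $(1+|j-k|^2/b^2)^{-1}$ of \cite{prbm,em}.

Write $\mathcal G(M)=(2\pi)^{-N^2/2}e^{-\tr M^2/2}$. By Weyl's integration formula, the pair $(V,H)$ has, up to simultaneous unitary conjugation, the law proportional to
\begin{equation}\label{twomatrix}
\lambda^N\,\mathcal G(VHV^*-H)\,e^{-\tr H^2/2n^2}\,dH\,dV .
\end{equation}
Here $dV$ is Haar measure on $U(N)$ and $dH$ is Lebesgue measure for the Hilbert-Schmidt norm. This is the grand canonical MNS ensemble in its critical regime.

Fix an energy $E\in\R$. Let $x_\alpha$ be the eigenvalues of $H-nE$ and $\psi_\alpha$ the normalized eigenvectors. We study the measures
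\[
\mu_\alpha=\sum_j|\psi_\alpha(j)|^2\delta_{v_j},\qquad \Xi_n=\sum_\alpha\delta_{(x_\alpha,\mu_\alpha)} .
\]
Probability measures on $\T$ carry the weak topology, and point configurations the vague one. Put
\[
\zeta=\lambda e^{-E^2/2},\quad f(k)=\frac{1}{1+\zeta^{-1}e^{k^2/2}},\quad
\rho=\int_\R f\,\frac{dk}{2\pi},\quad \chi=\frac{\int_\R f(1-f)\,dk}{\int_\R f\,dk}.
\]
The number $\chi\in(0,1)$ is the level compressibility of the model.

\begin{theorem}[Scaling limit]\label{th:limit}
As $n\to\infty$, $\Xi_n$ converges in law to a marked point process $\Xi$ which is stationary in $x$ and depends only on $\zeta$. The convergence also holds given the sites: $\E(F(\Xi_n)\mid v_1,\dots,v_N)\to\E F(\Xi)$ in probability for bounded continuous $F$. The intensity of $\Xi$ is $\rho\,dx\,\P_\zeta(d\mu)$ for a probability measure $\P_\zeta$.
\end{theorem}

Thus $\P_\zeta$ is the law of a typical eigenvector at energy $E$. We write $\E_\zeta$ for its expectation. A conformal automorphism $g$ of $\D$ acts on probability measures on $\T$ by
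\[
g\cdot\mu=\frac{g_*(|g'|\mu)}{\int|g'|\,d\mu}.
\]

\begin{theorem}[Conformal covariance]\label{th:conf}
For every automorphism $g$ of $\D$ and every bounded measurable $F$,
\begin{equation}\label{cov}
\E_\zeta\Big(F(g\cdot\mu)\int|g'|\,d\mu\Big)=\E_\zeta F(\mu).
\end{equation}
Equivalently, the distribution of $t\mu$ under $t^{-2}dt\,\P_\zeta(d\mu)$, $t>0$, is invariant under the maps $\mu\mapsto g_*(|g'|\mu)$.
\end{theorem}

\begin{remark}
The symmetry can be seen in a single step of the LME recursion. A resonance at distance $r$ splits a mass $t$ into $t_1=t\cos^2\theta$ and $t_2=t\sin^2\theta$ at a rate proportional to $r^{-1}dr\,d\theta/\sin^22\theta$ \cite{fkw}. Take $r=|v_1-v_2|$ and multiply by $t^{-2}dt$. The result is a multiple of $(t_1t_2)^{-3/2}|v_1-v_2|^{-1}dt_1dt_2\,m(dv_1)m(dv_2)$, which is invariant under $(v_i,t_i)\mapsto(g(v_i),|g'(v_i)|t_i)$.
\end{remark}

Let $\mathcal I_k$ be the dyadic partition of $\T$ into $2^k$ arcs. For $q>0$, $q\neq1$, define $d_k(q)$ by
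\[
\E_\zeta\sum_{I\in\mathcal I_k}\mu(I)^q=2^{-k(q-1)d_k(q)},
\]
and let $\underline d(q)$ and $\overline d(q)$ be its lower and upper limits as $k\to\infty$. Let
\[
P_z(v)=\frac{1-|z|^2}{|v-z|^2},\qquad u(z)=u_\mu(z)=\int P_z\,d\mu .
\]
So $u(z)$ is the density of $\mu$ near $z/|z|$, smoothed on the scale $1-|z|$.

\begin{theorem}[Multifractality]\label{th:mf}
The following hold for every $\zeta>0$.

\emph{(i)} For $0<q<1$ the limit $d(q)=\lim_k d_k(q)$ exists. The anomalous exponent $\Delta_q=(1-q)(1-d(q))$ is concave in $q$ and satisfies
\begin{equation}\label{Delta}
\Delta_q=\Delta_{1-q},\qquad 0<\Delta_q<\tfrac12,\qquad \Delta_q(1-\Delta_q)\leq\chi\,q(1-q).
\end{equation}

\emph{(ii)} For all $q>0$, $q\neq1$, we have $0<\underline d(q)\leq\overline d(q)<1$. Both tend to $1$ as $q\to0$ and to $1-\chi$ as $q\to1$.

\emph{(iii)} Almost surely, as $t\uparrow1$, we have $u(tv)=(1-t)^{\chi+o(1)}$ for $m$-almost every $v$, and $u(tv)=(1-t)^{-\chi+o(1)}$ for $\mu$-almost every $v$. In particular $\mu$ is singular and has no atoms.
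\end{theorem}

The symmetry in \eqref{Delta} was predicted in \cite{mfme}, and the value $1-\chi$ at $q=1$ agrees with the conjecture of \cite{bg}. Finally, consider the inverse participation ratios $P(q,\psi)=\sum_j|\psi(j)|^{2q}$ of the finite matrix.

\begin{corollary}\label{cor:ipr}
For $q>0$, $q\neq1$, define $D_n(q)$ by
\[
\E\sum_{x_\alpha\in[0,1]}P(q,\psi_\alpha)=n^{-(q-1)D_n(q)} .
\]
Then $0<\liminf_n D_n(q)\leq\limsup_n D_n(q)<1$.
\end{corollary}

Below, the constants $c,C>0$ may depend on $b$ and $E$, and in Sections 6 and 8 also on $q$. They never depend on $n$ or $z$.

\section{Some background on matrix Brownian motion and spherical functions}

Consider Hermitian Brownian motion, with transition density $\mathcal G$ at time $1$, started from a diagonal matrix with distinct entries. The following is Dyson's description of it; see \cite[Section 4.3]{agz} and \cite{by}. The eigenvalues $\gamma_\alpha(t)$ are Brownian motions conditioned not to collide. Their transition density is
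\begin{equation}\label{km}
\prod_{\alpha<\beta}\frac{y_\beta-y_\alpha}{x_\beta-x_\alpha}\,
\det\Big[\frac{e^{-(x_\alpha-y_\beta)^2/2t}}{\sqrt{2\pi t}}\Big].
\end{equation}
The eigenvectors $U(t)e_\alpha$ can be chosen so that $U(0)=1$ and
\begin{equation}\label{flow}
dUe_\alpha=\sum_{\beta\neq\alpha}\frac{dZ_{\beta\alpha}}{\gamma_\alpha-\gamma_\beta}Ue_\beta-\frac12\sum_{\beta\neq\alpha}\frac{dt}{(\gamma_\alpha-\gamma_\beta)^2}Ue_\alpha .
\end{equation}
Here the $Z_{\alpha\beta}=\overline{Z_{\beta\alpha}}$, $\alpha<\beta$, are complex Brownian motions with $\E|Z_{\alpha\beta}(t)|^2=t$, independent of each other and of the eigenvalues.

Give $\D$ the hyperbolic metric $2|dz|/(1-|z|^2)$, with gradient $\nabla$ and Laplacian $\mathcal L$. We always write $r=\dist(0,z)$. On radial functions $\mathcal L=\partial_r^2+\coth r\,\partial_r$. Harnack's inequality says that $|\nabla\log u|\leq1$ for positive harmonic $u$, so $e^{-r}\leq u_\mu(z)\leq e^r$. The spherical functions $\omega_s=\omega_{1-s}$ are given by
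\begin{equation}\label{spherical}
\omega_s(\dist(z,z'))=\int P_z^s\,P_{z'}^{1-s}\,dm,
\end{equation}
and satisfy $\mathcal L\omega_s=-s(1-s)\omega_s$. We have $\omega_{1/2}(r)\leq C(1+r)e^{-r/2}$, and \eqref{spherical} gives
\begin{equation}\label{sphbound}
e^{-sr}\leq\omega_s(r)\leq\omega_{1/2}(r)^{2s}\quad(0\leq s\leq\tfrac12),\qquad
|\omega_s|\leq\omega_{1/2}\quad(\re s=\tfrac12).
\end{equation}
We need the hyperbolic form of Bochner's theorem.

\begin{theorem}[see \cite{fh}]\label{th:bochner}
Let $\phi$ be continuous with $\phi(0)=1$. The kernel $\phi(\dist(z,z'))$ is positive definite on $\D$ if and only if $\phi=\int\omega_s\,\sigma(ds)$ for a probability measure $\sigma$ on $[0,\frac12]\cup(\frac12+i[0,\infty))$.
\end{theorem}

We also use the Gaussian Poincar\'e and concentration inequalities, and the Mecke formula and Harris inequality for Poisson processes \cite{lp}. The last of these implies that a Poisson process reweighted by a decreasing function is stochastically smaller than the original process.

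\section{Convergence of the eigenvectors}

A \emph{loop} is a continuous path $\gamma:[0,1]\to\R$ with $\gamma(0)=\gamma(1)$. This common value is its \emph{root}. Two loops \emph{meet} if they agree at some time. For a function $a:\R\to[0,\lambda]$, let $\Lambda_a$ be the measure on loops under which the root has density $a(x)/\sqrt{2\pi}$ and the loop is a Brownian bridge. For integrable $a$, the \emph{gas} $\xi_a$ is the Poisson process of intensity $\Lambda_a$, conditioned on no two loops meeting.

The gas is dominated by the Poisson process of intensity $\Lambda_\lambda$. In particular, the number of roots in a unit interval has all moments, uniformly in $a$. By the Mecke formula, the pair intensity of the gas is at most $\Lambda_\lambda\otimes\Lambda_\lambda$ restricted to pairs that do not meet.

To each loop we attach an independent uniform phase $D_\alpha\in\T$, and to each pair a Brownian motion $Z_{\alpha\beta}$ as above. We call these the \emph{noise}. For a finite set $S$ of loops, let $U^S$ be the solution at time $1$ of \eqref{flow} for the loops in $S$. Put $V^S=U^S\diag(D_\alpha)$, a unitary operator on $\ell^2(S)$.

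The next lemma is the description of \eqref{twomatrix} as matrix quantum mechanics with a twisted boundary condition \cite{bk,mns}. For the eigenvalues, see also \cite{joh}.

\begin{lemma}\label{le:loops}
Let $a_n(x)=\lambda e^{-(E+x/n)^2/2}$ and $\xi_n=\xi_{a_n}$. Up to simultaneous conjugation, $(V,H-nE)$ has the law of $(V^{\xi_n},\diag(x_\alpha))$, where the $x_\alpha$ are the roots of $\xi_n$. In this representation $\mu_\alpha$ is the spectral measure of $V$ at $e_\alpha$.
\end{lemma}

\begin{proof}
Diagonalize $H-nE$ in \eqref{twomatrix} and write $X=\diag(x_\alpha)$. The radial part of $dH$ times $\int\mathcal G(VXV^*-X)\,dV$ is the density \eqref{km} at $y=x$, $t=1$. By the Karlin-McGregor formula, this is $(2\pi)^{-N/2}$ times the probability that independent bridges rooted at the $x_\alpha$ do not meet. So the eigenvalues have the stated law.

Given $X$ and $V$, run a Hermitian Brownian bridge from $X$ to $VXV^*$. Given only $X$, its law up to a time $t<1$ is Wiener measure multiplied by a function of the eigenvalues at time $t$. Hence the eigenvalue paths are the bridges of \eqref{km}, that is, independent Brownian bridges conditioned not to meet. Also \eqref{flow} holds with independent $Z$. At time $1$ we have $UXU^*=VXV^*$, so $U^*V$ is diagonal. It is uniform and independent of the bridge, because multiplying $V$ on the right by a diagonal unitary matrix changes neither its law nor $VXV^*$.
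\end{proof}

We first show that the gas is local. The proof is the exchange argument of \cite{vdb}.

\begin{lemma}\label{le:local}
Let $L\geq1$ and $\epsilon_L=Ce^{-c\sqrt L}$.

\emph{(i)} If $a=a'$ on $[-2L,2L]$, the laws of the loops of $\xi_a$ and of $\xi_{a'}$ rooted in $[-L,L]$ are within $\epsilon_L$ in total variation.

\emph{(ii)} The laws of $\xi_a$ and $\xi_{a'}$ are always within $\int|a-a'|$ in total variation.

\emph{(iii)} If $F$ and $F'$ depend on the loops rooted in two intervals at distance more than $L$, and on their noise, then $|\mathrm{Cov}(F,F')|\leq2\epsilon_L^{1/2}\|F\|_4\|F'\|_4$.
\end{lemma}

\begin{proof}
Take independent gases $\xi_a,\xi_{a'}$ and an interval $J$, with $a=a'$ within distance $L$ of $J$. On each side of $J$ fix $\lfloor\sqrt L\rfloor$ points at spacing $\sqrt L$, all within distance $L$ of $J$. Call a point free if it lies in the range of no loop of either gas.

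In the dominating Poisson process, the expected number of loops of oscillation at least $\sqrt L$ that cover one of these points is at most $Ce^{-cL}$. The other loops cover the points on one side independently, and miss each with probability at least $c$. So with probability at least $1-\epsilon_L$ there is a free point on each side.

On this event, exchange between the two gases the loops lying between the two outermost free points. These points depend only on the union of the gases, and loops separated by a free point cannot meet. The exchange is therefore a measure preserving involution. This gives (i). For (iii), average over the noise, take $a'=a$, and let $J$ be the interval belonging to $F$. The covariance is $\E((F(\xi_a)-F(\xi_{a'}))F'(\xi_a))$, and the above event contributes zero to it. Now use H\"older's inequality.

For (ii) we may assume $a\leq a'$, by passing through $\min(a,a')$. Color the loops according to $\Lambda_{a'}=\Lambda_a+\Lambda_{a'-a}$. A loop of the second color appears with probability at most $\int(a'-a)$, and conditioning on its absence gives $\xi_a$.
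\end{proof}

By (i), the gases with $a=\zeta1_{[-L,L]}$ converge locally in total variation to a stationary infinite gas $\xi$. It inherits the Poisson bounds and (iii). Together with its noise it is thus ergodic under integer translations. By (i) and (ii),
\begin{equation}\label{tv}
\text{$\xi_n$ and $\xi$ differ on $[-L,L]$ by at most $\epsilon_L+CL^2/n$ in total variation.}
\end{equation}

Next we truncate the flow. The equation in the proof is a variant of the eigenvector moment flow \cite{by}. For a Lipschitz function $h:\R\to[0,1]$ of compact support, put
\[
\mathcal E(h)=\iint\frac{(h(x)-h(y))^2}{(x-y)^2}\,dx\,dy .
\]

\begin{lemma}\label{le:trunc}
For the gas $\xi_n$ or $\xi$, there are functions $\delta_\alpha$ of the loops with
\[
\E\sum_{h(x_\alpha)=1}\delta_\alpha^2\leq C\mathcal E(h)
\]
and the following property. If $h(x_\alpha)=1$ and $S\subset S'$ are finite sets containing $S_0=\{\beta:h(x_\beta)>0\}$, then
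\[
\E\big(\|V^{S'}e_\alpha-V^Se_\alpha\|^2\mid\text{\rm loops}\big)\leq2\delta_\alpha .
\]
\end{lemma}

\begin{proof}
Condition on the loops. Put $c_{\alpha\beta}=(\gamma_\alpha-\gamma_\beta)^{-2}$ for $\alpha\neq\beta$ and $c_{\alpha\alpha}=0$. By It\^o's formula, $y_\alpha(t)=\E\re\langle U^S(t)e_\alpha,U^{S'}(t)e_\alpha\rangle$, $\alpha\in S$, solves
\[
\dot y_\alpha=\sum_{\beta\in S}c_{\alpha\beta}(y_\beta-y_\alpha)-\frac{y_\alpha}2\sum_{\beta\in S'\setminus S}c_{\alpha\beta},\qquad y_\alpha(0)=1 .
\]
Write $h_\alpha=h(x_\alpha)$. Let $k$ vanish off $S_0$ and solve $\dot k_\alpha=\sum_\beta c_{\alpha\beta}(k_\beta-k_\alpha)$ on $S_0$, with the sum over the whole gas and $k(0)=h$. The maximum principle gives $0\leq k\leq y$, so we may take $\delta_\alpha=1-k_\alpha(1)$. Let $Q_t$ be the form $Q_t(k,k)=\sum_{\alpha<\beta}c_{\alpha\beta}(k_\alpha-k_\beta)^2$. Then
\[
\frac{d}{dt}\|k-h\|^2=-2Q_t(k,k)+2Q_t(k,h)\leq\tfrac12Q_t(h,h).
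\]
It remains to show that $\E Q_t(h,h)\leq C\mathcal E(h)$.

Take two independent bridges with roots at distance $d$, and let $\tau=t(1-t)$. Their difference $Y$ at time $t$ is Gaussian with mean $d$ and variance $2\tau$. Given $Y>0$, they do not meet with probability $(1-e^{-dY/t})(1-e^{-dY/(1-t)})\leq d^2Y^2/\tau$. Splitting according to whether $Y\geq d/2$, we get
\[
\E(Y^{-2};\text{ no meeting})\leq\frac4{d^2}+\frac{d^2}{\tau}e^{-d^2/16\tau}\leq\frac C{d^2}.
\]
The bound on the pair intensity finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:limit}]
Let $h=1$ on $[-L,L]$, $h(x)=\log(L^2/|x|)/\log L$ for $L\leq|x|\leq L^2$, and $h=0$ elsewhere. Then $\mathcal E(h)\leq C/\log L$. By Lemma \ref{le:trunc}, each $V^Se_\alpha$ converges in probability as $S$ increases to $\xi$ along intervals of roots. The limit does not depend on the intervals. It defines an isometry $V$ of $\ell^2(\xi)$, and the lemma extends to $S'=\xi$. For contractions, strong convergence implies strong convergence of all powers. So the spectral measures of $V^S$ at $e_\alpha$ converge to a measure $\mu_\alpha$ with
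\[
\int v^k\,d\mu_\alpha=\langle e_\alpha,V^ke_\alpha\rangle,\qquad k\geq0 .
\]
This defines the stationary process $\Xi$.

By \eqref{tv} we can couple $\xi_n$ and $\xi$, with their noise, so that they agree on $[-L_n^2,L_n^2]$ with probability tending to one, where $L_n\to\infty$ slowly. Apply Lemma \ref{le:trunc} in both gases, with $S$ the loops rooted in this interval. It gives $V^{\xi_n}e_\alpha\to Ve_\alpha$ in probability for each $\alpha\in\xi$. The same then holds for all powers, so $\Xi_n\to\Xi$.

Given the sites, the laws of $H$ and $H+t$ are within $|t|\sqrt N/n$ in total variation, because the diagonal entries have variance $n^2$. Hence $\E(F(\Xi_n)\mid\text{sites})$ changes by $o(1)$ in $L^1$ if $F$ is replaced by its average $\bar F$ over a fixed number of consecutive integer translations. By ergodicity, the variance of $\bar F(\Xi)$ tends to zero as this number grows. This proves the conditional convergence. The density is computed in the next lemma.
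\end{proof}

Write $j=j(\mu)=|\int v\,d\mu|$, so that $j(\mu_\alpha)=|V_{\alpha\alpha}|$.

\begin{lemma}\label{le:chi}
The roots of $\xi$ have density $\rho$, and $\E_\zeta j^2=\chi$.
\end{lemma}

\begin{proof}
Let $\rho_0(\zeta)$ be the density and let $\rho_1(\zeta)=\E\sum_{x_\alpha\in[0,1]}|V_{\alpha\alpha}|^2$. Both are at most $\zeta$, and both are continuous by Lemmas \ref{le:local} and \ref{le:trunc}. For finite $n$, independence of the phases gives $\E|\tr V|^2=\E\sum_\alpha|V_{\alpha\alpha}|^2$. Integrating over $E$, we obtain from \eqref{global} and dominated convergence that for all $\lambda>0$
\[
\int\rho_0(\lambda e^{-E^2/2})\,dE=\log(1+\lambda),\qquad
\int\rho_1(\lambda e^{-E^2/2})\,dE=\frac{\lambda}{1+\lambda}.
\]
This transform is injective, since applying it twice to $\rho_i$ gives $2\pi\int_0^\lambda\rho_i(\zeta)\,d\zeta/\zeta$. In polar coordinates in the $(k,E)$ plane one checks that $\int f\,dk/2\pi$ and $\int f(1-f)\,dk/2\pi$ solve the two equations.
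\end{proof}

\section{Conformal covariance of the limit}

The measure \eqref{twomatrix} has an exact M\"obius symmetry, broken only by the factor $e^{-\tr H^2/2n^2}$. We show that the effect of this factor on a single eigenvector vanishes as $n\to\infty$.

\begin{proof}[Proof of Theorem \ref{th:conf}]
Take $V$ diagonal, and let $\nu$ be \eqref{twomatrix} without the factor $e^{-\tr H^2/2n^2}$. Fix $y\in\R$ and $g$, and put $A=\diag|g'(v_j)|$. Consider the map
\[
v_j\mapsto g(v_j),\qquad H\mapsto H'=y+A^{-1/2}(H-y)A^{-1/2}.
\]
Since $|g(v)-g(v')|^2=|g'(v)||g'(v')||v-v'|^2$, it preserves $\tr(VHV^*-H)^2$. It multiplies $\prod_{j<k}|v_j-v_k|^2\prod_jm(dv_j)$ by $(\det A)^N$ and $dH$ by $(\det A)^{-N}$. So it preserves $\nu$.

Suppose that $y$ is a simple eigenvalue of $H$, with eigenvector $\psi$ and intensity $\mu$. Then $A^{1/2}\psi$ is an eigenvector of $H'$ with eigenvalue $y$ and intensity $g\cdot\mu$. If $H$ is perturbed so that the eigenvalue moves by $x$, the eigenvalue of $H'$ moves by $x/\int|g'|\,d\mu$ to first order. Write $E_\alpha=nE+x_\alpha$, let $\nu_y$ be the surface measure $\sum_\alpha\delta(E_\alpha-y)\,\nu$, and put $T_gF(\mu)=F(g\cdot\mu)\int|g'|\,d\mu$. We have shown that
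\begin{equation}\label{exact}
\int F(\mu)\,e^{-\tr H^2/2n^2}d\nu_y=\int T_gF(\mu)\,e^{-\tr H'^2/2n^2}d\nu_y .
\end{equation}

Let $F$ be a smooth function of finitely many integrals $\int f_i\,d\mu$ with smooth $f_i$. This class is preserved by each $T_g$. Take the one-parameter group
\[
g_t(z)=\frac{z-\tanh t}{1-z\tanh t},\qquad |g_t'(v)|=1+2t\re v+O(t^2),
\]
and let $\mathcal DF=\partial_tT_{g_t}F|_{t=0}$. Integrate \eqref{exact} over $y\in[nE,nE+1]$ and differentiate at $t=0$. This is allowed because $\tr H'^2\geq\frac12\tr H^2-Cn^2N$ for small $t$, and \eqref{twomatrix} has finite mass for all values of its parameters. We get
\begin{equation}\label{ward}
\E\sum_{x_\alpha\in[0,1]}\mathcal DF(\mu_\alpha)=-\frac2{n^2}\,\E\sum_{x_\alpha\in[0,1]}\sum_\beta E_\beta(E_\beta-E_\alpha)F(\mu_\alpha)\re V_{\beta\beta},
\end{equation}
with matrix elements taken in the eigenbasis of $H$.

Let $\tilde V$ be obtained from $V$ by $D_\beta\mapsto-D_\beta$, and let $\tilde\mu_\alpha$ be its spectral measure at $e_\alpha$. This operation preserves the law and changes the sign of $V_{\beta\beta}$. So in the term indexed by $\beta$ we may replace $F(\mu_\alpha)$ by $\frac12(F(\mu_\alpha)-F(\tilde\mu_\alpha))$. Since the $f_i$ are smooth, there are rapidly decreasing $c_k$ with
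\begin{align*}
|F(\mu_\alpha)-F(\tilde\mu_\alpha)|&\leq\sum_{k\geq1}c_k|(V^k-\tilde V^k)_{\alpha\alpha}|\\
&\leq\sum_{k\geq1}c_k\sum_{l=1}^k\big(|(V^l)_{\alpha\beta}|^2+|(\tilde V^{k-l})_{\beta\alpha}|^2\big).
\end{align*}
Here we used $V^k-\tilde V^k=2\sum_{l=1}^kV^le_\beta e_\beta^*\tilde V^{k-l}$. After bounding $|V_{\beta\beta}|$ by $1$, we can change $\tilde V$ back to $V$ in the expectation. For $l\in\Z$ the numbers $|(V^l)_{\beta\alpha}|^2$ sum to one over $\beta$, and
\[
\sum_\beta(E_\beta-E_\alpha)^2|(V^l)_{\beta\alpha}|^2=\|[H,V^l]e_\alpha\|^2\leq l^2\|[H,V]\|^2 .
\]
As $|E_\alpha|\leq Cn$, the right side of \eqref{ward} is bounded in absolute value by
\[
C_F\,\E\sum_{x_\alpha\in[0,1]}\Big(\frac{\|[H,V]\|^2}{n^2}+\frac{\|[H,V]\|}{n}\Big).
\]
Given the sites, $VHV^*-H$ is Hermitian with independent Gaussian entries of variance at most $1$. Hence $\E\|[H,V]\|^4\leq C\,\E N^2\leq Cn^2$, and the bound is $O(n^{-1/2})$.

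By Theorem \ref{th:limit}, $\E_\zeta\mathcal DF=0$. Applied to $T_{g_t}F$, this shows that $\E_\zeta T_{g_t}F$ is constant in $t$. Rotations preserve the model, and together with the $g_t$ they generate all automorphisms. This proves \eqref{cov}. The second formulation follows by rescaling the variable $t$.
\end{proof}

The limit has a second symmetry. Define an analytic function $B$ on $\D$ by
\[
\frac1{1-B(z)}=\int\frac{\mu(dv)}{1-z\bar v}.
\]
Then $u(z)=(1-|B(z)|^2)/|1-B(z)|^2$, so $B$ maps $\D$ to $\D$ and $u(z)=P_{B(z)}(1)$. In other words, $\mu$ is a Clark measure of $B$. This correspondence is used for multiplicative chaos in \cite{hs}.

\begin{lemma}\label{le:clark}
Under $\P_\zeta$, the function $e^{i\theta}B$ has the same law as $B$.
\end{lemma}

\begin{proof}
For finite $n$, let $\Pi=1-e_\alpha e_\alpha^*$. Decomposing $\langle e_\alpha,(1-zV^*)^{-1}e_\alpha\rangle$ according to the returns to $e_\alpha$ gives
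\[
B_\alpha(z)=\sum_{k\geq1}z^k\langle e_\alpha,V^*(\Pi V^*)^{k-1}e_\alpha\rangle .
\]
So multiplying $D_\alpha$ by $e^{-i\theta}$ multiplies $B_\alpha$ by $e^{i\theta}$. The invariance passes to the limit, since $B$ depends continuously on $\mu$.
\end{proof}

\section{Scaling of moments for $0<q<1$}

For real $q$ let $\phi_q(r)=\E_\zeta u(z)^q$. The identity $P_{g(z)}(g(v))|g'(v)|=P_z(v)$ gives
\[
u_{g\cdot\mu}=\frac{u_\mu\circ g^{-1}}{u_\mu(g^{-1}(0))},\qquad \int|g'|\,d\mu=u_\mu(g^{-1}(0)).
\]
Theorem \ref{th:conf} therefore says that
\begin{equation}\label{homog}
\E_\zeta\Phi(u\circ g)=\E_\zeta\Phi(u)
\end{equation}
for every functional $\Phi\geq0$ that is homogeneous of degree one.

\begin{lemma}\label{le:phi}
For all real $q$ we have $\phi_q=\phi_{1-q}$ and
\begin{align}
\E_\zeta\big(u(z)^qu(z')^{1-q}\big)&=\phi_q(\dist(z,z')),\label{twopoint}\\
\mathcal L\phi_q(r)&=-q(1-q)\,\E_\zeta\big(u(z)^qj^2\big).\label{laplace}
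\end{align}
\end{lemma}

\begin{proof}
By \eqref{homog}, the left side of \eqref{twopoint} is an invariant function of the pair $(z,z')$. Taking $z'=0$ gives \eqref{twopoint}, and taking $z=0$ then gives the symmetry. Since $u$ is harmonic,
\[
\mathcal L\phi_{1-q}(r)=-q(1-q)\,\E_\zeta\big(u(0)^qu(z)^{1-q}|\nabla\log u(z)|^2\big).
\]
Apply \eqref{homog} with an automorphism that exchanges $0$ and $z$, and note that $|\nabla\log u(0)|=j$.
\end{proof}

The relation between the symmetry $q\leftrightarrow1-q$ and spherical functions is known from the sigma model \cite{mfme,glmz}. Here the source of the map $B$ carries a hyperbolic symmetry as well as its target, and this gives more.

\begin{proposition}\label{pr:exist}
For $0<q<1$ there is a probability measure $\sigma_q$ as in Theorem \ref{th:bochner} with $\phi_q=\int\omega_s\,\sigma_q(ds)$. The limit
\[
\Delta_q=-\lim_{r\to\infty}r^{-1}\log\phi_q(r)
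\]
exists, is concave in $q$, and satisfies $\Delta_q=\Delta_{1-q}$, $\Delta_q(1-\Delta_q)\leq\chi q(1-q)$ and $0\leq\Delta_q<\min(q,1-q)$.
\end{proposition}

\begin{proof}
Average \eqref{twopoint} over the rotations in Lemma \ref{le:clark}. By \eqref{spherical},
\[
\phi_q(\dist(z,z'))=\E_\zeta\,\omega_q\big(\dist(B(z),B(z'))\big).
\]
The kernel $\omega_q(\dist(\cdot,\cdot))$ is positive definite. So is its pullback by $B$, and so is an average of such pullbacks. Theorem \ref{th:bochner} now gives $\sigma_q$.

By \eqref{laplace} and Lemma \ref{le:chi}, $1-\phi_q(r)\sim\chi q(1-q)r^2/4$ as $r\to0$. Also $1-\omega_s\geq0$ and $(1-\omega_s(r))/r^2\to s(1-s)/4$. Fatou's lemma gives
\[
\int s(1-s)\,\sigma_q(ds)\leq\chi q(1-q)<\tfrac14 .
\]
Hence the support of $\sigma_q$ meets $[0,\frac12)$. Its smallest real point $\Delta_q$ satisfies the stated inequalities, and \eqref{sphbound} gives $\phi_q(r)=e^{-\Delta_qr+o(r)}$. Concavity follows from H\"older's inequality and the symmetry from Lemma \ref{le:phi}.
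\end{proof}

We now pass from $u$ to the masses of arcs. Let $r_k=k\log2$, let $z_k\geq0$ be the point at distance $r_k$ from $0$, and let $J_k$ be the arc centered at $1$ with $m(J_k)=2^{-k}$. By rotation invariance,
\[
m_k:=\E_\zeta\big(2^k\mu(J_k)\big)^q=2^{k(q-1)(1-d_k(q))}.
\]

\begin{lemma}\label{le:box}
For $q>0$, $q\neq1$, we have $\log m_k=\log\phi_q(r_k)+o(k)$. In particular, for $0<q<1$ the limit $d(q)$ exists and $(1-q)(1-d(q))$ is the number $\Delta_q$ of Proposition \ref{pr:exist}.
\end{lemma}

\begin{proof}
The value $u(z_k)$ is comparable to $\sum_{i=0}^k2^{i-k}\,2^i\mu(J_i)$. Hence $m_k\leq C\phi_q(r_k)$. For $q>1$, $m_i$ increases with $i$ by Jensen's inequality, and Minkowski's inequality gives $\phi_q(r_k)\leq Cm_k$.

For $q<1$ we have $\phi_q(r_k)\leq C\sum_{i\leq k}2^{-q(k-i)}m_i$ and $m_i\leq2^{-\Delta_qi+o(i)}$. Since $\Delta_q<q$, the terms with $i\leq(1-\epsilon)k$ are negligible compared to $\phi_q(r_k)$. So $m_i\geq2^{-\Delta_qk-o(k)}$ for some $i\in((1-\epsilon)k,k]$. Subadditivity of $x\mapsto x^q$ gives $m_k\geq2^{-(k-i)(1-q)}m_i\geq2^{-\epsilon k}m_i$. Let $\epsilon\to0$.
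\end{proof}

\section{Scaling of moments near $q=0$ and $q=1$}

So far nothing excludes $\Delta_q=0$. By \eqref{laplace}, we need to know that the weight $u(z)^q$ does not distort the distribution of $j$ too much, however close $z$ is to the circle. The main result of this section is the following.

\begin{proposition}\label{pr:tilt}
As $q\to0$ from either side,
\[
\sup_{z\in\D}\bigg|\frac{\E_\zeta(u(z)^qj^2)}{\E_\zeta u(z)^q}-\chi\bigg|\to0 .
\]
\end{proposition}

Fix $z$, write $u_\alpha=u_{\mu_\alpha}(z)$, and put
\[
W=\sum_\alpha\frac{u_\alpha}{1+x_\alpha^2},\qquad Y=\sum_\alpha\frac1{1+x_\alpha^2}.
\]
Translating the spectrum by $t$ changes $W$ by a factor of at most $(1+|t|)^2$, whatever $z$ is. We first show that a weight which varies slowly under translations cannot distort local statistics. We then show that $u_\alpha$ is comparable to $W$ when $|x_\alpha|\leq1$.

Let $\mathsf T_l$ denote translation of $\xi$ and its noise by $l\in\Z$. Call a function $X\geq0$ of these data \emph{quasi-local} if there are $a>0$ and variables $X^{(R)}$, depending only on the loops rooted in $[-R,R]$ and their noise, such that $\sup_R\|X^{(R)}\|_4<\infty$ and $\|X-X^{(R)}\|_2=O(R^{-a})$.

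\begin{lemma}\label{le:weight}
Let $X$ be quasi-local and $\epsilon>0$. There is $\theta>0$ such that
\[
|\E(wX)-\E w\,\E X|\leq\epsilon\,\E w
\]
for every $w\geq0$ in $L^2$ that satisfies $w\circ\mathsf T_l\leq(1+|l|)^\theta w$ for all $l\in\Z$.
\end{lemma}

\begin{proof}
In this proof the constants depend on $X$. Let $\mathcal A_LX=L^{-1}\sum_{l=0}^{L-1}X\circ\mathsf T_l$. By stationarity, for any $X'\geq0$,
\begin{equation}\label{avg}
L^{-\theta}\,\E(w\mathcal A_LX')\leq\E(wX')\leq L^\theta\,\E(w\mathcal A_LX').
\end{equation}
Fix an integer $L\geq2$. Put $L_k=L^{2^k}$, $X_0=X$ and $X_{k+1}=|\mathcal A_{L_k}X_k-\E X_k|$. We claim that
\begin{equation}\label{decay}
\|X_{k+1}\|_2\leq CL_k^{-c},
\end{equation}
with constants independent of $k$ and $L$.

Let $R=L_k^{1/2}$ and define $\tilde X_k$ by the same recursion, started from $X^{(R)}$. Averaging, centering and taking absolute values are $1$-Lipschitz maps of $L^2$. So $\|X_k-\tilde X_k\|_2\leq CR^{-a}$. Moreover $\|\tilde X_k\|_4\leq C2^k\leq C\log L_k$, and $\tilde X_k$ depends only on the data in $[-3R,3R]$. By Lemma \ref{le:local}(iii), the variance of $\mathcal A_{L_k}\tilde X_k$ is at most $C(\log L_k)^2(R/L_k+\epsilon_R^{1/2})$. This proves \eqref{decay}.

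By \eqref{avg}, $\E(wX_k)\leq L_k^\theta(\E X_k\,\E w+\E(wX_{k+1}))$. Iterating gives
\[
\E(wX_1)\leq\E w\sum_{k=1}^K(L_1\cdots L_k)^\theta\,\E X_k+(L_1\cdots L_K)^\theta\|w\|_2\|X_{K+1}\|_2 .
\]
Here $L_1\cdots L_k\leq L_k^2=L_{k-1}^4$. If $\theta\leq c/8$, the last term vanishes as $K\to\infty$ and the sum is at most $CL^{-c/2}$. Thus $|\E(w\mathcal A_LX)-\E w\,\E X|\leq CL^{-c/2}\E w$. Choose $L$ large and then $\theta$ small, and use \eqref{avg} once more.
\end{proof}

\begin{lemma}\label{le:ql}
The variables $(1+Y)^2$, $\sum_{x_\alpha\in[0,1]}1$ and $\sum_{x_\alpha\in[0,1]}|V_{\alpha\alpha}|^2$ are quasi-local.
\end{lemma}

\begin{proof}
For the first two this follows from Poisson domination. For the third, let $S_\alpha=\{\beta:|x_\beta-x_\alpha|\leq3L\}$. Use Lemma \ref{le:trunc} with the piecewise linear $h$ that equals $1$ on $[-L,L]$ and $0$ off $[-2L,2L]$. Here $\mathcal E(h)$ does not depend on $L$, so the Cauchy-Schwarz inequality gives
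\[
\E\sum_{|x_\alpha|\leq L}\|Ve_\alpha-V^{S_\alpha}e_\alpha\|^2\leq C\sqrt L .
\]
By stationarity, the sum over $x_\alpha\in[0,1]$ has mean at most $CL^{-1/2}$. So replacing $V_{\alpha\alpha}$ by $V^{S_\alpha}_{\alpha\alpha}$ causes an error $O(L^{-1/4})$ in $L^1$. The error is at most the number of roots in $[0,1]$, hence bounded in $L^3$, and therefore $O(L^{-1/16})$ in $L^2$.
\end{proof}

For the comparison of $u_\alpha$ with $W$ we return to the finite matrix. Since $s_n\geq1/5$, given the sites we can write $H-nE$ as $G/\sqrt5$ plus an independent matrix, where $G$ is a GUE matrix with entries of variance $1$.

\begin{lemma}\label{le:gauss}
Let $M=M_0+G/\sqrt5$, with $M_0$ a fixed Hermitian matrix of any size, and let $A$ be a fixed positive definite matrix. Let $x_\alpha,\psi_\alpha$ be the eigenvalues and eigenvectors of $M$, put $u_\alpha=\langle\psi_\alpha,A\psi_\alpha\rangle$, and define $W$ and $Y$ as above. If $\log w$ is a $1$-Lipschitz function of $M$ for the Hilbert-Schmidt norm, then
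\begin{equation}\label{gauss}
\E\Big(w\sum_{|x_\alpha|\leq1}(W/u_\alpha)^{1/50}\Big)\leq C\,\E\big(w(1+Y)^2\big)
\end{equation}
with an absolute constant $C$.
\end{lemma}

\begin{proof}
Let $R=(M-i)^{-1}$, so that $W=\|A^{1/2}R\|_\HS^2$ and $Y=\|R\|_\HS^2$. Since $dR=-R\,dM\,R$ and $\|R\|\leq1$, the functions $\log W$, $\log Y$ and $\log(1+Y)$ are $2$-Lipschitz. Put $\bar w=\exp\E\log w$ and $\bar Y=\exp\E\log(1+Y)$. Gaussian concentration gives $\|w\|_2\leq C\bar w$ and $\|Y\|_4\leq C\bar Y$. Let $\Theta$ be the maximum of $W/u_\alpha$ over $|x_\alpha|\leq1$, or $0$ if there is no such eigenvalue. We shall prove that
\begin{equation}\label{smallball}
\P(\Theta>1/s)\leq C\bar Ys^{1/11},\qquad 0<s\leq1 .
\end{equation}
The sum in \eqref{gauss} is at most $2Y\Theta^{1/50}$, and $4/50<1/11$. So by H\"older's inequality, \eqref{smallball} bounds the left side of \eqref{gauss} by $C\bar w\bar Y^2$. By Jensen's inequality, $\bar w\bar Y^2\leq\E(w(1+Y)^2)$.

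Let $K\geq1$ and $0<\kappa\leq1/3$. Write $M=M_1+\kappa G'$ with $G'$ a GUE matrix independent of $M_1$, and condition on $M_1$.

\emph{Step 1: finitely many directions see all the relevant eigenvectors.} Let $\Phi=h(Y)R$, where $h$ is $1$ on $[0,K]$, $0$ on $[2K,\infty)$ and linear in between. For an orthonormal basis $(Q_i)$ of the Hermitian matrices we have $\sum_i\|RQ_iR\|_\HS^2=Y^2$. The gradient of $h(Y)$ has norm at most $4$. The Poincar\'e inequality thus gives $\E\|\Phi-\E\Phi\|_\HS^2\leq C\kappa^2K^2$.

Suppose that $Y\leq K$ and $\|\Phi-\E\Phi\|\leq1/5$. If $|x_\alpha|\leq1$, then $\|(\E\Phi)\psi_\alpha\|\geq2^{-1/2}-1/5>1/2$. Now $\|\E\Phi\|\leq1$ and $\|\E\Phi\|^2_\HS\leq2K$. So $\E\Phi$ has at most $16K$ right singular vectors with squared singular value at least $1/8$, and together they carry at least $1/8$ of the mass of $\psi_\alpha$. One of these vectors $e$ therefore satisfies
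\[
|\langle e,\psi_\alpha\rangle|^2\geq\tau:=1/(128K).
\]

\emph{Step 2: a fixed direction.} Fix a unit vector $e$. Let $t=\langle e,Me\rangle$, let $\eta$ be the projection of $Me$ on $e^\perp$, and let $M'$ be the compression of $M$ to $e^\perp$. These three are independent. Put
\[
\varphi(x)=e-(M'-x)^{-1}\eta,\qquad T(x)=\|A^{1/2}(M'-x)^{-1}\|_\HS .
\]
Almost surely the $x_\alpha$ are the solutions of $x+\langle\eta,(M'-x)^{-1}\eta\rangle=t$, and $\psi_\alpha$ is proportional to $\varphi(x_\alpha)$. At $x_\alpha$ the left side of this equation has derivative $\|\varphi(x_\alpha)\|^2=|\langle e,\psi_\alpha\rangle|^{-2}$. The density of $t$ is at most $1/\kappa$. Changing variables from $t$ to $x$, we get for $F\geq0$
\begin{equation}\label{specav}
\E\sum_\alpha|\langle e,\psi_\alpha\rangle|^2F(x_\alpha,\eta,M')\leq\frac1\kappa\int\E F(x,\eta,M')\,dx .
\end{equation}

With $R'=(M'-i)^{-1}$ extended by zero, we have
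\[
R=R'+\varphi(i)e^*R,\qquad\varphi(i)=\varphi(x)-(i-x)R'(M'-x)^{-1}\eta .
\]
For $|x|\leq1$ also $\|A^{1/2}R'\|_\HS\leq\sqrt2\,T(x)$. Hence
\[
\sqrt W\leq\|A^{1/2}\varphi(x)\|+4T(x)\|\varphi(x)\| .
\]
Call $\alpha$ bad if $|x_\alpha|\leq1$, $|\langle e,\psi_\alpha\rangle|^2\geq\tau$ and $u_\alpha\leq sW$. At $x=x_\alpha$ we then have $\|\varphi\|\leq\tau^{-1/2}$ and $\|A^{1/2}\varphi\|\leq(sW/\tau)^{1/2}$. If $s\leq\tau/4$, it follows that
\begin{equation}\label{bad}
\|A^{1/2}\varphi(x)\|\leq8\sqrt s\,T(x)/\tau .
\end{equation}

For fixed $x$ and $M'$, the vector $A^{1/2}\varphi(x)$ is complex Gaussian, with a covariance $\Sigma$ of trace $\kappa^2T(x)^2$. Whatever its mean, for $y>0$
\[
\E\exp(-\|A^{1/2}\varphi(x)\|^2/y)\leq\det(1+\Sigma/y)^{-1}\leq y/\tr\Sigma .
\]
So \eqref{bad} has probability at most $Cs/(\tau\kappa)^2$. By \eqref{specav}, the expected number of bad $\alpha$ is at most $Cs/(\tau\kappa)^3$.

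\emph{Step 3.} Apply Step 2 to each vector from Step 1, and average over $M_1$. For $s\leq\tau/4$ we obtain
\[
\P(\Theta>1/s)\leq\P(Y>K)+C\kappa^2K^2+CK^4\kappa^{-3}s .
\]
Take $K=s^{-1/11}$ and $\kappa=K^{-2}/3$. This proves \eqref{smallball} for $s$ below an absolute constant, which suffices.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:tilt}]
Let $|q|\leq1/100$. Apply Lemma \ref{le:gauss} to $H-nE$, with $A=\diag P_z(v_j)$ and $w=\min(W^q,K)$. Since $u_\alpha\leq e^r$, Poisson domination controls the tails of the sums $W$ and $Y$ uniformly in $n$. So they converge jointly with $\Xi_n$. Let $n\to\infty$, using Fatou's lemma on the left, and then let $K\to\infty$. We find that \eqref{gauss} holds for $\Xi$ with $w=W^q$, for every $z$.

This $w$ satisfies the translation bound of Lemma \ref{le:weight} with $\theta=2|q|$. It is also in $L^2$. Indeed $e^{-r}Y\leq W\leq e^rY$. By Lemma \ref{le:local}(iii) and Chebyshev's inequality, $[-L,L]$ contains no root with probability at most $C/L$, so $\P(Y<y)\leq C\sqrt y$.

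If $x_\alpha\in[0,1]$, then $W/u_\alpha\geq1/2$, and hence
\[
|u_\alpha^q-W^q|\leq C|q|\,W^q(W/u_\alpha)^{1/50}.
\]
Let $X_\alpha$ be either $1$ or $|V_{\alpha\alpha}|^2$, and put $X=\sum_{x_\alpha\in[0,1]}X_\alpha$. By \eqref{gauss} and Lemmas \ref{le:weight} and \ref{le:ql},
\begin{align*}
\E\sum_{x_\alpha\in[0,1]}u_\alpha^qX_\alpha&=\E(W^qX)+O(|q|)\,\E\big(W^q(1+Y)^2\big)\\
&=(\E X+o(1))\,\E W^q
\end{align*}
as $q\to0$, uniformly in $z$. The two values of $\E X$ are $\rho$ and $\rho\chi$. Taking the ratio gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:mf}]
Let $y=\phi_q'/\phi_q$. Harnack's inequality gives $|y|\leq|q|$. By \eqref{laplace} and Proposition \ref{pr:tilt},
\[
y'+y\coth r=-q(1-q)(\chi+o(1))-y^2=-q(\chi+o(1))
\]
as $q\to0$, uniformly in $r$. Multiplying by $\sinh r$ and integrating gives $y=-q(\chi+o(1))\tanh(r/2)$. Therefore
\begin{equation}\label{slope}
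\log\phi_{1-q}(r)=\log\phi_q(r)=-2q(\chi+o(1))\log\cosh(r/2),
\end{equation}
again as $q\to0$ and uniformly in $r$.

In particular $\Delta_q>0$ for small $q>0$. By concavity and symmetry this holds for all $q\in(0,1)$. Together with Proposition \ref{pr:exist} and Lemma \ref{le:box}, this proves (i).

By \eqref{slope} and Lemma \ref{le:box}, $\underline d(q)$ and $\overline d(q)$ tend to $1-\chi$ as $q\to1$. The limit at $q=0$ follows from $\Delta_q<q$. By H\"older's inequality $d_k(q)$ is non-increasing in $q$. So $d(q)\geq1-\chi$ for $q<1$, and $\overline d(q)\leq1-\chi$ for $q>1$. Since $\mu(I)\leq1$, the product $(q-1)d_k(q)$ is non-decreasing in $q$, so $\underline d(q)>0$ for all $q>1$. With (i), this proves (ii).

Let $\epsilon>0$. Markov's inequality and \eqref{slope}, with a small $q$ of each sign, show that
\[
\E_\zeta\,m\{v:|\log u(z_kv)+\chi r_k|>\epsilon r_k\}
\]
decays exponentially in $k$. For $v\in I\in\mathcal I_k$ we have $\mu(I)\leq Cm(I)u(z_kv)$, and $u(z_kv)$ varies by a bounded factor over $I$. So $\E_\zeta\int u(z_kv)^{q}\mu(dv)\leq C\phi_{1+q}(r_k)$ for $|q|\leq1$. In the same way as before,
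\[
\E_\zeta\,\mu\{v:|\log u(z_kv)-\chi r_k|>\epsilon r_k\}
\]
decays exponentially. The Borel-Cantelli lemma and Harnack's inequality give the two asymptotics in (iii). They hold on disjoint sets, so $\mu$ is singular. At an atom we would have $u(tv)\geq c/(1-t)$, which is excluded since $\chi<1$.
\end{proof}

\section{The inverse participation ratios}

\begin{proof}[Proof of Corollary \ref{cor:ipr}]
We first give a rate of convergence. For the finite matrix,
\begin{equation}\label{rate}
\Big|\E\sum_{x_\alpha\in[0,1]}u_{\mu_\alpha}(z)^q-\rho\,\phi_q(r)\Big|\leq Ce^{Cr}n^{-1/20}.
\end{equation}
Let $L=\lfloor n^{1/4}\rfloor$, and let $S$ be the set of loops rooted in $[-L,L]$. Translating the spectrum by at most $L$ changes the law by $O(n^{-1/4})$ in total variation. By the Cauchy-Schwarz inequality, we may thus replace the sum in \eqref{rate} by $(2L)^{-1}\sum_{\alpha\in S}$ at a cost $Ce^{qr}n^{-1/8}$.

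Use Lemma \ref{le:trunc} with the piecewise linear $h$ that equals $1$ on $[-L+1,L-1]$ and $0$ off $[-L,L]$. Here $\mathcal E(h)\leq C\log L$. So in both $\xi_n$ and $\xi$,
\[
\E\sum_{\alpha\in S}\|Ve_\alpha-V^Se_\alpha\|^2\leq C\sqrt{L\log L}.
\]
We have $u_{\mu_\alpha}(z)=2\re\langle e_\alpha,(1-\bar zV)^{-1}e_\alpha\rangle-1$, and $V^S$ preserves $\ell^2(S)$. By the resolvent identity and the Cauchy-Schwarz inequality, replacing $V$ by $V^S$ changes the mean of $(2L)^{-1}\sum_{\alpha\in S}u_{\mu_\alpha}(z)^q$ by at most $Ce^{Cr}L^{-1/5}$. By \eqref{tv}, the resulting means for $\xi_n$ and $\xi$ differ by at most $Ce^{qr}n^{-1/4}$. This proves \eqref{rate}.

Let $q>1/2$ and $k=\lfloor\gamma\log_2n\rfloor$. Since $\phi_q(r)\geq e^{-qr}$, we can fix $\gamma\in(0,1)$ so small that the error in \eqref{rate} is $o(\phi_q(r_k))$ at $r=r_k$. For every probability measure $\mu$,
\[
\int u_\mu(z_kv)^q\,m(dv)\quad\text{is comparable to}\quad2^{k(q-1)}\sum_{I\in\mathcal I_k}\mu(I)^q .
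\]
Indeed, the Poisson kernel is comparable to $2^k/(1+l^2)$ at a distance of $l$ arcs, and $\sum_l(1+l^2)^{-\min(q,1)}<\infty$. With Lemma \ref{le:box} we get
\[
\E\sum_{x_\alpha\in[0,1]}\sum_{I\in\mathcal I_k}\mu_\alpha(I)^q=2^{-k(q-1)d_k(q)+o(k)}.
\]

The pair factors in \eqref{sites} are at most $1$, so the sites are dominated by a Poisson process of intensity $\lambda n\,m$. Outside an event of probability smaller than any power of $n$, each $I\in\mathcal I_k$ therefore contains at most $Cn2^{-k}$ sites. Then $P(q,\psi_\alpha)$ lies between $\sum_I\mu_\alpha(I)^q$ and $(Cn2^{-k})^{1-q}\sum_I\mu_\alpha(I)^q$. The exceptional event is negligible, since all the sums involved are at most $N^2$. Hence
\[
\gamma\,d_k(q)-o(1)\leq D_n(q)\leq1-\gamma(1-d_k(q))+o(1),
\]
and Theorem \ref{th:mf}(ii) gives the claim for $q>1/2$.

Finally let $q\leq1/2$. By H\"older's inequality $D_n(q)\geq D_n(3/4)-o(1)$. Also $(1-q)D_n(q)$ is convex in $q$, and its value at $q=0$ is at most $1+o(1)$. Interpolating between $0$ and $3/4$ gives $\limsup_nD_n(q)<1$.
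\end{proof}

\section{Discussion and open problems}

\subsection{Equally spaced sites}
By the conditional statement in Theorem \ref{th:limit}, the limit $\Xi$ is that of a band matrix with independent entries on a typical configuration of sites. It does not cover the equally spaced configuration. For that configuration we lose the independent phases $D_\alpha$, which we used in Section 5. In line with \cite{km}, we conjecture that the lattice model converges to the same family of limits, with $\zeta$ determined by its density of states. The real symmetric model considered in \cite{fkw} also remains open, since Lemma \ref{le:loops} is special to the unitary class.

\subsection{The range $q>1$ and freezing}
For $q>1$ the function $\omega_q$ is not positive definite, and we have not shown that $\underline d(q)=\overline d(q)$. Nor have we shown that $D_n(q)$ converges. For the LME recursion, the convergence of the normalized participation ratios for $\frac12<q<1$ and a phase transition at some $q_c>1$ are established in \cite{fkw}. Both are now well-posed questions about the measure $\P_\zeta$.

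\subsection{Small and large bandwidth}
As $b\to0$ we have $1-\chi\sim\sqrt2\,\pi b\,e^{-E^2/2}$. The LME recursion predicts that $d(q)$ is proportional to $b\,\Gamma(q-\frac12)/\Gamma(q)$ for $q>\frac12$, which diverges at $q=\frac12$. The last inequality in \eqref{Delta} can be written as
\[
(1-q)\,d(q)^2+(2q-1)\,d(q)\geq q(1-\chi).
\]
For $q>\frac12$ this is a lower bound of order $b$ with a pole at the same point. At the point itself it gives $d(\frac12)\geq\sqrt{1-\chi}$, which is of order $\sqrt b$. So the divergence in the recursion reflects a true non-analyticity in $b$. We have not derived the LME coefficient itself. For large $b$ the expected spectrum is $\Delta_q\approx\chi q(1-q)$ \cite{em}, which would make the inequality asymptotically sharp.

\end{document}
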